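\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathbb F}
\newcommand{\hC}{\widehat{\mathcal C}}
\newcommand{\hX}{\widehat X}
\newcommand{\hS}{\widehat S}
\newcommand{\hchi}{\widehat\chi}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\defn}[1]{{\bf #1}}

\begin{document}

\title[Nearly optimal bounds for compressible types]{Nearly optimal bounds for compressible types and the recursive teaching dimension}
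\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-empty closed set system of VC-dimension $d$ has an
$O(d^2)$-compressible element, answering a question of Bays, Kaplan and Simon.
We also construct finite set systems in which every element needs a teaching
set of size $\Omega(d^2/\log d)$. So the quadratic bound is optimal up to a
logarithmic factor, and the conjecture that the recursive teaching dimension is
linear in the VC-dimension is false. The same two bounds hold for writing a
type as a rounded average of compressible types.
\end{abstract}

\maketitle

\section{Introduction}

A $\phi$-type is \emph{$k$-compressible} if each of its finite parts follows
from at most $k$ of its formulas. A cut in a linear order is $2$-compressible,
while the type of a new element of a pure infinite set is not $k$-compressible
for any $k$. Bays, Kaplan and Simon \cite{BKS} proved that for an NIP formula
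the compressible types are nevertheless dense. Behind this is a statement about
set systems. Let $\kappa(d)$ be the least $k$ such that every non-empty closed
$\C\subseteq 2^A$ of VC-dimension at most $d$ has a $k$-compressible element.
Then \cite[Theorem~3.4]{BKS} says that $\kappa(d)\le 2^{d+1}(d-2)+d+4$, and
\cite[Remark~3.6]{BKS} asks for the best bound, in particular whether a
quadratic one holds.

When $A$ is finite, an element is $k$-compressible exactly when its values at
some $k$ points distinguish it from all the others. In learning theory such a
set of points is called a teaching set, and the finite version of $\kappa(d)$ is
the largest possible \emph{recursive teaching dimension} \cite{ZLHZ} of a class
of VC-dimension $d$. H.~U.~Simon and Zilles \cite{SZ} asked whether this is
$O(d)$, and a positive answer has since been widely conjectured. Building on
\cite{Kuh,MSWY}, Chen, Cheng and Tang \cite{CCT} proved an exponential upper
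bound, which Hu, Wu, Li and Wang \cite{HWLW} lowered to $39.3752d^2-3.6330d$.
As far as we know, the best lower bound has been the ratio $5/3$ of \cite{CCT}.
Compton, Pabbaraju and Zhivotovskiy \cite{CPZ} proved lower bounds for greedy
methods of finding teaching sets, but these do not apply to the optimum.

In this paper we determine $\kappa(d)$ up to a logarithmic factor: for all large
$d$,
\[ \frac{d^2}{10^6\log d}\ \le\ \kappa(d)\ \le\ \frac{15}{2}\,d\,(5d-1). \]
The upper bound (Theorem~\ref{thm:upper}) holds for all $d$. It comes from
inserting the counting argument of \cite{HWLW} into the Zorn's lemma argument of
\cite{BKS}.

The lower bound (Theorem~\ref{thm:lower}) is our main result. It is witnessed by
finite set systems, so it refutes the linear conjecture. We describe an
operation on set systems which adds $k$ to the size of the smallest teaching
set, but multiplies a suitable bound on the number of traces by only a power of
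$k$. The operation can be applied about $k/\log k$ times while the VC-dimension
remains $O(k)$. We have not been able to remove the factor $\log d$
(Question~\ref{q:gap}).

We also obtain the following.

$\bullet$ For an NIP formula of dual VC-dimension $d$, a consistent conjunction
of $l$ instances extends to an $(l+O(d^2))$-compressible type
(Corollary~\ref{cor:local}). Up to the logarithm this is optimal, even for
stable formulas (Corollary~\ref{cor:localLower}).

$\bullet$ Every element of a closed set system of VC-dimension $d$ is a rounded
average of $O(d^2)$-compressible elements (Theorem~\ref{thm:average}). The
corresponding bound in \cite[Section~5]{BKS} is an iterated exponential.

Our lower bound does not apply to sample compression schemes, where the retained
points need not imply the other labels. For those, Cai et al.\ \cite{Cai}
recently obtained size $O(d^2\log^2d)$.

\section{Preliminaries}

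\subsection{Set systems and VC-dimension}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. Subsets of $A$ are
identified with elements of the compact space $2^A$. For $\C\subseteq2^A$ and
$Z\subseteq A$, the elements of $\C|_Z=\{c|_Z\mid c\in\C\}$ are the
\defn{traces} of $\C$ on $Z$. The set $Z$ is \defn{shattered} if $\C|_Z=2^Z$,
and $\vc(\C)$ is the largest size of a finite shattered set. Let
$\pi_\C(n)=\max\{|\C|_Z|\mid |Z|\le n\}$.

\begin{fact}\cite[Lemmas~6.3 and~6.4]{Sim}\label{fact:sauer}
If $\vc(\C)\le d$, then $\pi_\C(n)\le\binom n{\le d}:=\sum_{i\le d}\binom ni$,
and the dual set system has VC-dimension less than $2^{d+1}$.
\end{fact}

By the binomial theorem, $\binom n{\le d}\le x^{-d}(1+x)^n$ for $0<x\le1$. In
particular $\binom n{\le d}\le(en/d)^d$ for $1\le d\le n$.

The next fact is used only in Section~\ref{sec:average}.

\begin{fact}\cite{VC,Tal}\label{fact:approx}
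There is a constant $C_0$ with the following property. Let $\mathcal F$ be a set
system of VC-dimension at most $d$ on a finite probability space $(\Omega,\mu)$,
let $0<\epsilon<1$, and let $N\ge C_0(d+1)/\epsilon^2$ be an integer. Then there
are $x_1,\dots,x_N\in\Omega$ such that for each $F\in\mathcal F$, the proportion
of $i$ with $x_i\in F$ is within $\epsilon$ of $\mu(F)$.
\end{fact}

\subsection{Compressibility and teaching sets}

A \defn{partial element} of $\C\subseteq2^A$ is some $p\in\C|_D$ with
$D\subseteq A$. We put $\C_p=\{c\in\C\mid c\supseteq p\}$, and write
$p\vdash p'$ if $\C_p\subseteq\C_{p'}$.

\begin{definition}
A partial element $p\in\C|_D$ is \defn{$k$-compressible} in $\C$ if for each
finite $D_0\subseteq D$ there is $D_1\subseteq D$ with $|D_1|\le k$ and
$p|_{D_1}\vdash p|_{D_0}$.
\end{definition}

For $D=A$ this is the definition in \cite{BKS}. The following lemma is also
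extracted from there.

\begin{lemma}\label{lem:compose}
Let $\C$ be closed. If $p\in\C|_D$ is $k$-compressible in $\C$ and $c\in\C_p$ is
$l$-compressible in $\C_p$, then $c$ is $(k+l)$-compressible in $\C$.
\end{lemma}
\begin{proof}
Given a finite $A_0\subseteq A$, take $A_1$ with $|A_1|\le l$ and
$c|_{A_1\cup D}\vdash c|_{A_0}$. By compactness we may replace $D$ here by a
finite subset, and then by a subset of size at most $k$.
\end{proof}

Suppose $A$ is finite. A \defn{teaching set} for $c\in\C$ is a set
$Q\subseteq A$ on which $c$ differs from every other element of $\C$. Let
$\td(\C)$ be the least size of a teaching set for any element of $\C$. Then
$\td(\C)\le\kappa(\vc(\C))$. The \defn{recursive teaching dimension} of $\C$ is
the maximum of $\td(\C')$ over non-empty $\C'\subseteq\C$, so it is at least
$\td(\C)$.

\section{Density of compressibility with a quadratic bound}

We first treat set systems and then translate to local types.

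\subsection{Closed set systems}

The count of traces in the next proof is that of \cite{HWLW}. The use of a
maximal compressible partial element is from \cite{BKS}.

\begin{lemma}\label{lem:descent}
Let $\C\subseteq2^A$ be closed and non-empty, let $n\ge1$, and suppose
$\pi_\C(n+1)\le(5/3)^{n+1}$. Then there is a $3n$-compressible partial element
$p$ with $\pi_{\C_p}(n)\le(5/3)^n$.
\end{lemma}
\begin{proof}
The empty function is $3n$-compressible. The union of a chain of
$3n$-compressible partial elements is a partial element by compactness, and it
is $3n$-compressible. So there is a maximal one, $p\in\C|_D$.

Suppose $|Z|\le n$ and $T=\C_p|_Z$ has more than $(5/3)^n$ elements. We may
assume $Z\cap D=\emptyset$, and clearly $Z\neq\emptyset$. Say that $f\in T$
\emph{forces} $a\in D$ if $f\vdash p|_{\{a\}}$. Each $f\in T$ extends to a trace
of $\C$ on $Z\cup\{a\}$, and to two traces if it does not force $a$. There are
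fewer than $\frac53|T|$ such traces, so fewer than $\frac23|T|$ elements of $T$
fail to force $a$.

Let $D_0\subseteq D$ be finite, and take $D_1\subseteq D$ with $|D_1|\le3n$ and
$p|_{D_1}\vdash p|_{D_0}$. By averaging, some $f\in T$ forces all points of
$D_1$ outside a set $D_2\subseteq D_1$ of size at most $2n$. Then
\[ (p\cup f)|_{D_2\cup Z}\vdash(p\cup f)|_{D_0\cup Z}
   \qquad\text{and}\qquad |D_2\cup Z|\le3n. \]
A single $f$ admits such a set $D_2\subseteq D$ for every $D_0$: otherwise pick
a bad $D_0$ for each of the finitely many $f$, and consider their union. For
this $f$, the partial element $p\cup f$ is $3n$-compressible, contradicting
maximality.
\end{proof}

\begin{theorem}\label{thm:upper}
Every non-empty closed $\C\subseteq2^A$ with $\vc(\C)\le d$ has a
$\frac{15}2d(5d-1)$-compressible element.
\end{theorem}
\begin{proof}
We show by induction on $n\ge1$ that a non-empty closed $\C$ with
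$\pi_\C(n)\le(5/3)^n$ has a $\frac32n(n-1)$-compressible element. For $n=1$,
$\C$ is a singleton. The inductive step follows from Lemmas~\ref{lem:descent}
and~\ref{lem:compose}, since $\frac32n(n-1)+3n=\frac32(n+1)n$.

If $d=0$ then $\C$ is a singleton. Otherwise take $n=5d$. By
Fact~\ref{fact:sauer} and the estimate after it with $x=1/4$,
\[ \pi_\C(5d)\le4^d(5/4)^{5d}=(5^5/256)^d\le(5^5/243)^d=(5/3)^{5d}.\qedhere \]
\end{proof}

\subsection{Local types}

Let $\phi(x,y)$ be a formula, $A$ a set of parameters for $y$, and $\pi(x)$ a
partial type. The space $S^\pi_\phi(A)$ of complete $\phi$-types over $A$
consistent with $\pi$ is a closed subset of $2^A$. Its VC-dimension is at most
the dual VC-dimension $\vc^*(\phi)$. Compressibility in this set system is
called compressibility \defn{modulo $\pi$}.

\begin{corollary}\label{cor:local}
Suppose $\vc^*(\phi)\le d$ and $A'\subseteq A$. Every $p'\in S^\pi_\phi(A')$
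which is $l$-compressible modulo $\pi$ extends to some $p\in S^\pi_\phi(A)$ which
is $\bigl(l+\frac{15}2d(5d-1)\bigr)$-compressible modulo $\pi$. In particular
this holds for every $p'\in S^\pi_\phi(A')$ when $|A'|\le l$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:upper} to the set of extensions of $p'$, and then
Lemma~\ref{lem:compose}.
\end{proof}

\section{Set systems without small teaching sets}

The main result of this section is the following.

\begin{theorem}\label{thm:lower}
For every sufficiently large $d$ there is a non-empty set system $\C$ on a
finite set with $\vc(\C)\le d$ and $\td(\C)\ge10^{-6}d^2/\log d$.
\end{theorem}

Section~\ref{sec:step} reduces the theorem to an inductive step.
Section~\ref{sec:erasure} supplies the one probabilistic ingredient, and
Section~\ref{sec:construction} defines the new set system. Its two required
properties are checked in Sections~\ref{sec:teaching} and~\ref{sec:counting}.

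\subsection{The inductive step}\label{sec:step}

Throughout the section $k$ is a sufficiently large integer, and
\begin{gather*}
B=k+2,\qquad H=kB+1,\qquad L=k^2,\qquad V=33k,\qquad m=20V,\\
\lambda=3/2,\qquad K=2k^5,\qquad P=k^{23},\qquad \Gamma=2\tbinom{2m}{\le V}.
\end{gather*}
A \defn{move} is an element of $\M=[B]\times[H]\times[k^6]$. Note that
$|\M|\le k^{10}$.

A \defn{coloured system} consists of a finite set $X$, a family $\C$ of subsets
of $X$ with $|\C|\ge2$, and a map $\chi:X\to S$ to a finite set of
\defn{colours}. For $Z\subseteq X$ and $u\in S$, let $Z_u=Z\cap\chi^{-1}(u)$.
Let
\[ \C^\downarrow=\{c\cap\chi^{-1}(U)\mid c\in\C,\ U\subseteq S\}. \]

\begin{definition}
A coloured system is \defn{$j$-tame} if $|S|\le B^j$ and, for every
$Z\subseteq X$ with $|Z|\le m$,
\begin{align}
\bigl|\C^\downarrow|_Z\bigr|&\le P^j\prod_{u\in S}(1+|Z_u|),\tag{I}\label{I}\\
\bigl|\C|_Z\bigr|&\le\Gamma P^j\lambda^{|\chi(Z)|}.\tag{II}\label{II}
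\end{align}
\end{definition}

Condition \eqref{II} is the one which bounds the VC-dimension. Condition
\eqref{I} handles traces with few colours, and it is what stops the large factor
$\Gamma$ from being paid again at each step.

\begin{proposition}\label{prop:step}
Suppose $B^{j+1}\le2^k$ and $(X,\C,\chi)$ is $j$-tame. Then there is a
$(j+1)$-tame system $(\hX,\hC,\hchi)$ with $\td(\hC)>\td(\C)+k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower} from Proposition~\ref{prop:step}]
Let $k=\lfloor d/660\rfloor$ and $J=\lfloor k/\log B\rfloor$. The power set of a
single point, with one colour, is $0$-tame. Applying the proposition $J$ times
gives a $J$-tame system $\C$ with
\[ \td(\C)\ge Jk\ge\frac{k^2}{2\log k}\ge\frac{d^2}{10^6\log d} \]
for large $d$. We have $P^J\le2^{23k}$ and $\Gamma\le2(40e)^V$. Also
$40e\,(3/4)^{20}<1/2$. So if $|Z|=m$, then by \eqref{II},
\[ 2^{-m}\bigl|\C|_Z\bigr|\le2^{23k+1}\bigl(40e\,(3/4)^{20}\bigr)^V
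   \le2^{23k+1-33k}<1. \]
Hence $\vc(\C)<m=660k\le d$.
\end{proof}

\subsection{Erasure schedules}\label{sec:erasure}

A \emph{word} is a finite sequence of moves, possibly empty. Suppose a set
$E(v)$ is given for each word $v$ with $1\le|v|\le L$. For $|vw|\le L$ put
\[ E(v;w)=\bigcup\{E(vw')\mid w'\text{ is a non-empty initial segment of }w\}. \]
We think of $E(v;w)$ as the set of colours erased by making the moves $w$ after
the moves $v$.

\begin{lemma}\label{lem:erasure}
Let $|T|\le2^k$. There are sets $E(v)\subseteq T$, for $1\le|v|\le L$, with the
following properties.
\begin{enumerate}[\rm(E1)]
\item If $|v|<L$, $(b,i)\in[B]\times[H]$, and $Y\subseteq T$ has at most $k$
elements, then there is a move $\mu=(b,i,a)$ with $E(v\mu)\cap Y=\emptyset$.
\item If $|v|=1$ and $|w|=L-1$, then $|T\setminus E(v;w)|\le V$.
\item If $|v|\le L$ and $Y\subseteq T$ has at most $m$ elements, then
\[ \sum_w\lambda^{|Y\setminus E(v;w)|}\le K\lambda^{|Y|}, \]
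where $w$ ranges over the words with $|vw|\le L$ and $|Y\setminus E(v;w)|>V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each element of $T$ into each $E(v)$ independently with probability
$\delta=(\ln k)/k$. We show that each property fails with probability $o(1)$ as
$k\to\infty$. The number of words of length at most $L$, and the number of
subsets of $T$ of size at most $m$, are both $\exp(O(k^2\ln k))$.

(E1) A given $E(v\mu)$ misses $Y$ with probability at least
$(1-\delta)^k\ge k^{-2}$. So all $k^6$ choices of $a$ fail with probability at
most $\exp(-k^4)$. Take a union bound over $v,b,i,Y$.

(E2) A union bound over $vw$ and over subsets of $T$ of size $V+1$ bounds the
probability of failure by
\[ |\M|^L\,2^{k(V+1)}\exp(-\delta(L-1)V)\le\exp\bigl(-23k^2\ln k+O(k^2)\bigr). \]

(E3) Fix $v$ and $Y$, and write $Y_w=Y\setminus E(v;w)$. For $0\le r\le L-|v|$
let
\[ W_r=\sum_{|w|=r,\ |Y_w|>V}\lambda^{|Y_w|-|Y|}. \]
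Suppose $r<L-|v|$, and condition on the sets $E(vw')$ with $1\le|w'|\le r$. Then
$W_{r+1}$ is at most the sum of the variables
$\xi_{w,\mu}=\lambda^{|Y_{w\mu}|-|Y|}$, where $|w|=r$, $|Y_w|>V$ and $\mu\in\M$.
These variables are independent and take values in $[0,1]$, and
\[ \mathbb E\,\xi_{w,\mu}=\lambda^{|Y_w|-|Y|}(1-\delta/3)^{|Y_w|}
   \le k^{-11}\lambda^{|Y_w|-|Y|}. \]
So their expectations sum to at most $|\M|k^{-11}W_r\le W_r/2$. Any
$[0,1]$-valued $\xi$ satisfies
$\mathbb E\exp(\xi)\le1+2\,\mathbb E\xi\le\exp(2\,\mathbb E\xi)$. Therefore the
conditional expectation of $\exp(W_{r+1})$ is at most $\exp(W_r)$.

Since $W_0\le1$, we get $\mathbb E\exp(W_r)\le e$ for all $r$, and so
$\Pr(W_r>k^3)\le\exp(1-k^3)$. By a union bound over $v,Y,r$, with probability
$1-o(1)$ all the $W_r$ are at most $k^3$. In that case
$\sum_rW_r\le(L+1)k^3\le K$.
\end{proof}

\subsection{The construction}\label{sec:construction}

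Fix $(X,\C,\chi)$ as in Proposition~\ref{prop:step}, with colour set $S$. Let
$\hS=[B]\times S$, so $|\hS|\le B^{j+1}\le2^k$. Fix sets $E(v)\subseteq\hS$ as in
Lemma~\ref{lem:erasure}.

Here is the idea. An element of $\hC$ is the state of a memory with $B$ slots,
into which elements of $\C$ are written one after another. A teaching set must
spend $\td(\C)$ points on the newest entry. If it has only $k$ further points,
then we can write one more entry without changing any of its points.

Three devices keep the system finite and its traces few. First, each entry is
written on a copy of $X$ whose name describes the earlier state. So the newest
entry visible in a trace almost determines the older ones. Second, each move
erases some colours from the older entries. This removes more traces than the
choice of the move creates. Third, names cannot describe earlier names
indefinitely, so an old entry is eventually spread over all names with the same
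hash value. For this we use the standard hashing by evaluation of polynomials.

\begin{definition}
A \defn{run} is a sequence $(\mu_0,f_0,\dots,\mu_n,f_n)$ with $n\ge0$,
$\mu_t=(b_t,i_t,a_t)\in\M$ and $f_t\in\C$. We say that \defn{block} $t$ is
written into \defn{slot} $b_t$ at time $t$. The \defn{epoch} of $t$ is
$\nu(t)=\lfloor t/L\rfloor$. Put
\[ v_t=\mu_{\nu(t)L}\cdots\mu_t\qquad\text{and}\qquad E_t=E(v_t). \]
For $s\le t\le n$ we make the following definitions.
\begin{itemize}
\item Block $s$ is \defn{present} at time $t$ if $b_r\ne b_s$ whenever
$s<r\le t$. Distinct blocks present at the same time lie in distinct slots.
\item The \defn{content} of block $s$ at time $t$ is
\[ f_{s,t}=\{x\in f_s\mid(b_s,\chi(x))\notin E_{s+2}\cup\dots\cup E_t\}. \]
The union is empty for $t\le s+1$, so $f_{s,s}=f_{s,s+1}=f_s$.
\item The \defn{blur index} $\rho(\nu,t)$ of epoch $\nu$ at time $t$ is $0$ if
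$t<(\nu+2)L$, and is $i_{(\nu+2)L}$ otherwise.
\item The \defn{snapshot} $\sigma_t$ consists of the word $v_t$ and the set of
tuples
\[ \bigl(b_s,\ f_{s,t},\ \min\{\nu(t)-\nu(s),2\},\ \rho(\nu(s),t)\bigr) \]
for the blocks $s<t$ present at time $t$.
\item The \defn{record} of block $t$ is
$h_t=(\sigma_{\nu(t)L},\dots,\sigma_t)$.
\end{itemize}
\end{definition}

There are finitely many possible snapshots, so the set $R$ of records of all
runs is finite. Choose a prime $q>H$ so large that
\[ \bigl(1+|R|(q+1)\bigr)^B\le q^{B+1}. \]
Let $\Theta$ be the set of polynomials over $\F_q$ of degree at most $B$. By the
choice of $q$, we can fix an injective coding of the partial functions from
$[B]$ to $R\times(\F_q\cup\{*\})$ by elements of $\Theta$. View $[H]$ as a subset
of $\F_q$, and for $\theta\in\Theta$ put
\[ [\theta]_0=\{\theta\},\qquad
   [\theta]_i=\{\theta'\in\Theta\mid\theta'(i)=\theta(i)\}\quad(i\in[H]). \]

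\begin{definition}
Given a run, define the \defn{tag} $\theta_\nu\in\Theta$ by recursion on $\nu$,
for $0\le\nu L\le n$. It is the code of the partial function which, for each
block $s<\nu L$ present at time $\nu L$, sends $b_s$ to
\[ \begin{cases}
(h_s,*)&\text{if }\nu(s)=\nu-1,\\
\bigl(h_s,\ \theta_{\nu(s)}(i_{(\nu(s)+2)L})\bigr)&\text{if }\nu(s)\le\nu-2.
\end{cases} \]
Write $\Theta_\nu=[\theta_\nu]_{\rho(\nu,n)}$. Let
\[ \hX=[B]\times R\times\Theta\times X,\qquad
   \hchi(b,h,\theta,x)=(b,\chi(x)). \]
The \defn{outcome} of the run is the subset
\[ \bigcup_{s\text{ present at time }n}
   \{b_s\}\times\{h_s\}\times\Theta_{\nu(s)}\times f_{s,n} \]
of $\hX$. The points of the term indexed by $s$ are \defn{contributed} by block
$s$. Finally, $\hC$ is the set of outcomes of all runs.
\end{definition}

Although there are infinitely many runs, $\hX$ and hence $\hC$ are finite. We
call the first and third coordinates of a point of $\hX$ its slot and its tag.

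\begin{remark}\label{rem:basic}
The following are immediate from the definitions.
\begin{enumerate}[(i)]
\item The records and tags of a run do not depend on $f_n$, and they are
unchanged when the run is extended.
\item $\Theta_\nu$ is determined by $\rho(\nu,n)$ and any one of its elements.
\end{enumerate}
\end{remark}

\subsection{Teaching sets}\label{sec:teaching}

\begin{lemma}\label{lem:teach}
We have $|\hC|\ge2$ and $\td(\hC)>\td(\C)+k$.
\end{lemma}
\begin{proof}
Let $c$ be the outcome of a run with last time $n$, and put
\[ X^*=\{b_n\}\times\{h_n\}\times\{\theta_{\nu(n)}\}\times X. \]
Block $n$ contributes the copy of $f_n$ in $X^*$. By Remark~\ref{rem:basic}(i),
replacing $f_n$ by another element of $\C$ changes this copy and nothing else.
In particular $|\hC|\ge|\C|\ge2$.

Let $Q\subseteq\hX$ with $|Q|\le\td(\C)+k$. We show that $Q$ is not a teaching
set for $c$. If $|Q\cap X^*|<\td(\C)$, we can change $f_n$ without changing the
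outcome on $Q$, and we are done.

Otherwise $Q'=Q\setminus X^*$ has at most $k$ points. Choose a further move
$\mu_{n+1}=(b,i,a)$ as follows.
\begin{itemize}
\item Let $b$ differ from $b_n$ and from the slots of the points of $Q'$. This
is possible as $B=k+2$. No point of $Q$ has slot $b$.
\item If $n+1=(\nu+2)L$ for some $\nu\ge0$, choose $i$ such that
$\theta(i)\ne\theta_\nu(i)$ for every tag $\theta\ne\theta_\nu$ of a point of
$Q'$. Each such tag excludes at most $B$ values of $i$, and $H>kB$. For other
$n$, let $i$ be arbitrary.
\item By (E1), choose $a$ such that $E_{n+1}\cap\hchi(Q')=\emptyset$.
\end{itemize}
Extend the run by $\mu_{n+1}$ and any $f_{n+1}\in\C$, and compare the new
outcome with $c$.

Nothing changes in slot $b_n$, since block $n$ is still present,
$f_{n,n+1}=f_n$, and $\rho(\nu(n),n+1)=0$. In a slot other than $b$ and $b_n$,
two kinds of change are possible. Points with colours in $E_{n+1}$ may be
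removed. If $n+1=(\nu+2)L$, points with tags in
$[\theta_\nu]_i\setminus\{\theta_\nu\}$ may be added. All points of $Q$ in such
slots belong to $Q'$, so neither change affects them.

Thus the new outcome agrees with $c$ on $Q$. Different choices of $f_{n+1}$ give
different outcomes, so one of them differs from $c$.
\end{proof}

\subsection{Counting traces}\label{sec:counting}

Fix $Z\subseteq\hX$ with $|Z|\le m$. For a non-empty subset $F$ of the outcome
of a run, the \defn{top block} of $F$ is the latest block which contributes a
point of $F$. To count traces, we choose for each one a run giving rise to it,
and list data from which the trace can be recovered.

\begin{lemma}\label{lem:I}
$\bigl|\hC^\downarrow|_Z\bigr|\le P^{j+1}\prod_{(b,u)\in\hS}(1+|Z_{(b,u)}|)$.
\end{lemma}
\begin{proof}
Let $F=Z\cap c\cap\hchi^{-1}(U)$ be non-empty, where $U\subseteq\hS$ and $c$ is
the outcome of a run with last time $n$. Let $t$ be the top block of $F$, and
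let $\nu=\nu(t)$. Let $Z'$ be the projection to $X$ of the set of points of $Z$
in slot $b_t$. Put
\[ g=\{x\in f_{t,n}\mid(b_t,\chi(x))\in U\}\in\C^\downarrow. \]
We claim that $F$ is determined by:
\begin{enumerate}[(a)]
\item a point of $F$ contributed by block $t$;
\item the indices $\rho(\nu,n)$ and, if $\nu>0$, $\rho(\nu-1,n)$;
\item for each colour $(b,u)$ with $b\ne b_t$, a point of $F$ of that colour, or
the information that there is none;
\item the trace $g\cap Z'$.
\end{enumerate}
From (a), (b) and Remark~\ref{rem:basic}(ii) we get $b_t$, $h_t$ and
$\Theta_\nu$. Then (d) gives the part of $F$ in slot $b_t$.

Now suppose (c) supplies a point $(b,h,\theta,x)$ of colour $(b,u)$. It is
contributed by a block $s<t$, which is present at time $t$ and so is listed in
$\sigma_t$ under slot $b$. As $h_t$ contains $\sigma_t$, we know $f_{s,t}$. We
also know $\rho(\nu(s),n)$: the snapshot tells us whether $\nu(s)$ is $\nu$,
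$\nu-1$ or smaller, in the first two cases we use (b), and in the third case the
index equals $\rho(\nu(s),t)$, which is listed. So $\theta$ determines
$\Theta_{\nu(s)}$. Colours are erased as a whole, so the part of $F$ of colour
$(b,u)$ is
\[ Z\cap\bigl(\{b\}\times\{h\}\times\Theta_{\nu(s)}\times
   (f_{s,t}\cap\chi^{-1}(u))\bigr). \]
This proves the claim.

There are at most $m(H+1)^2$ choices for (a) and (b). Given these, there are
$\prod_{b\ne b_t}\prod_u(1+|Z_{(b,u)}|)$ choices for (c). By \eqref{I} for $\C$,
and since $|Z'_u|\le|Z_{(b_t,u)}|$, there are at most
$P^j\prod_u(1+|Z_{(b_t,u)}|)$ choices for (d). Adding the empty trace and using
$1+m(H+1)^2\le P$ gives the result.
\end{proof}

\begin{lemma}\label{lem:II}
$\bigl|\hC|_Z\bigr|\le\Gamma P^{j+1}\lambda^{|\hchi(Z)|}$.
\end{lemma}
\begin{proof}
Put $Y=\hchi(Z)$. Call a trace $F\in\hC|_Z$ \emph{small} if $|\hchi(F)|\le V$,
and \emph{large} otherwise.

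A small trace is a trace of $\hC$ on $Z\cap\hchi^{-1}(U)$ for some
$U\subseteq Y$ with $|U|\le V$. By Lemma~\ref{lem:I} applied to these subsets of
$Z$, the number of small traces is at most
\[ P^{j+1}\sum_{U\subseteq Y,\ |U|\le V}\ \prod_{y\in U}2|Z_y|
   \le P^{j+1}\binom{2m}{\le V}=\tfrac12\Gamma P^{j+1}. \]
The inequality holds because the sum counts the subsets of $Z\times\{0,1\}$ of
size at most $V$ which have at most one element of each colour.

Now let $F$ be a large trace, arising from a run with last time $n$. Let $t$ be
its top block, let $\nu=\nu(t)$, and put
\[ Y^*=Y\setminus(E_{t+2}\cup\dots\cup E_n). \]
Every block $s$ contributing to $F$ has $s\le t$. So $\hchi(F)\subseteq Y^*$, and
hence $|Y^*|>V$.

It follows that $n<(\nu+2)L$. Indeed, otherwise the sets removed from $Y$ would
include $E_{(\nu+1)L+1},\dots,E_{(\nu+2)L-1}$, and (E2) would give $|Y^*|\le V$.
In particular $\Theta_\nu=\{\theta_\nu\}$. Put
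\[ Z''=\{x\in X\mid(b_t,h_t,\theta_\nu,x)\in Z\text{ and }
   (b_t,\chi(x))\in Y^*\}. \]

\begin{claim*}
The trace $F$ is determined by:
\begin{enumerate}[\rm(a)]
\item a point of $F$ contributed by block $t$;
\item the sequence of moves $\mu_{t+1},\dots,\mu_n$;
\item a point of $F$ contributed by a block of epoch $\nu-1$, or the information
that there is none;
\item the trace $f_t\cap Z''$.
\end{enumerate}
Moreover, $Y^*$ and $Z''$ are determined by {\rm(a)} and {\rm(b)}.
\end{claim*}
\begin{proof}
From (a) we read off $b_t$, $h_t$ and $\theta_\nu$, and hence $\sigma_t$ and
$v_t$. Together with (b), this gives $E_{t+1},\dots,E_n$, and so $Y^*$ and
$Z''$. Then (d) gives the part of $F$ in slot $b_t$.

The slots $b_{t+1},\dots,b_n$ hold blocks later than $t$, so they contain no
point of $F$. Every other occupied slot holds a block $s<t$ listed in
$\sigma_t$. As $s+2\le t+1$, its content $f_{s,n}$ is obtained from $f_{s,t}$ by
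erasing the colours in $E_{t+1}\cup\dots\cup E_n$. It remains to find $h_s$ and
$\Theta_{\nu(s)}$. The snapshot tells us which of the following cases holds.
\begin{itemize}
\item $\nu(s)=\nu$. The position of $s$ in the epoch is that of the last move in
$v_t$ with slot $b_s$. The record $h_s$ is the corresponding initial segment of
$h_t$, and $\Theta_{\nu(s)}=\{\theta_\nu\}$.
\item $\nu(s)\le\nu-2$. Block $s$ was present at time $\nu L$. So $\theta_\nu$
codes $h_s$ and the value of $\theta_{\nu(s)}$ at the point
$\rho(\nu(s),n)=\rho(\nu(s),t)$. This point is listed in $\sigma_t$, so we know
$\Theta_{\nu(s)}$.
\item $\nu(s)=\nu-1$. Again $\theta_\nu$ codes $h_s$. Since $t<(\nu+1)L$, the
index $\rho(\nu-1,n)$ can be read from $v_t$ and (b). If (c) supplies a point,
its tag determines $\Theta_{\nu-1}$ by Remark~\ref{rem:basic}(ii). If not, block
$s$ contributes nothing to $F$.\qedhere
\end{itemize}
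\end{proof}

There are at most $m(m+1)$ choices for (a) and (c). Given (a) and (b), there are
at most $\Gamma P^j\lambda^{|Y^*|}$ choices for (d), by \eqref{II} for $\C$ and
since $|\chi(Z'')|\le|Y^*|$. So we fix (a), and bound the sum of
$\lambda^{|Y^*|}$ over the possible sequences (b).

The empty sequence gives $\lambda^{|Y|}$. For the others, fix $\mu_{t+1}$, which
determines $v_{t+1}$. Write $\mu_{t+2}\cdots\mu_n=ww'$, where $w$ consists of
the moves made in the epoch of $t+1$. Since $n<(\nu+2)L$, the word $w'$ is either
empty or an initial segment of the moves of the next epoch. Therefore
\[ Y^*=Y'\setminus E(\emptyset;w'),\qquad\text{where}\quad
   Y'=Y\setminus E(v_{t+1};w), \]
and $|Y'|\ge|Y^*|>V$. By (E3), the sum over $w'$ is at most $K\lambda^{|Y'|}$.
By (E3) again, the sum of this over $w$ is at most $K^2\lambda^{|Y|}$.

So the number of large traces is at most
\[ m(m+1)\bigl(1+|\M|K^2\bigr)\,\Gamma P^j\lambda^{|Y|}
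   \le\tfrac12\Gamma P^{j+1}\lambda^{|Y|}, \]
because $m(m+1)(1+|\M|K^2)=O(k^{22})$. Adding the small traces gives the result.
\end{proof}

Lemmas~\ref{lem:teach}, \ref{lem:I} and~\ref{lem:II} prove
Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:lower}.

\subsection{Consequences}

\begin{corollary}\label{cor:localLower}
Let $d$ be sufficiently large, and let $r=10^{-6}d^2/\log d$.
\begin{enumerate}[\rm(i)]
\item There is a finite class of VC-dimension at most $d$ whose recursive
teaching dimension is at least $r$. In particular $\kappa(d)\ge r$.
\item There are a stable formula $\phi(x,y)$ with $\vc^*(\phi)\le d$ and a
finite set $A$ such that no complete $\phi$-type over $A$ is $l$-compressible
for any $l<r$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\C\subseteq2^A$ be given by Theorem~\ref{thm:lower}. This proves (i). For
(ii), let $\phi(x,y)$ be $y\in x$ in the finite two-sorted structure
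$(\C,A,\in)$. Its space of $\phi$-types over $A$ is $\C$.
\end{proof}

The logarithm appears because each step multiplies our bound on the number of
traces by a power of $k$ instead of by a constant.

\begin{question}\label{q:gap}
Is $\kappa(d)=\Theta(d^2)$, or can the upper bound be improved to $o(d^2)$?
\end{question}

\section{Rounded averages of compressible types}\label{sec:average}

Let $\alpha\in[1/2,1)$. We say that $c^*\in2^A$ is the
\defn{$\alpha$-rounded average} of $c_1,\dots,c_n$ if for every $a\in A$ we have
$c_i(a)=c^*(a)$ for more than $\alpha n$ indices $i$. In this section we prove
\cite[Theorem~5.2]{BKS} with a quadratic bound on the compressibility.

\subsection{Superdensity}

The next lemma is a version of the superdensity result of
\cite[Section~5.3]{BKS}, and rests on the same maximal alternation argument. We
apply that argument to all coordinates of a tuple at once, which makes the bound
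linear in the length of the tuple.

\begin{lemma}\label{lem:superdense}
Let $\C\subseteq2^A$ be closed with $\vc(\C)\le d$, and let $c^*\in\C$. Let $\U$
be an ultrafilter on a set $I$, and let
$\bar a_s=(a_{s,1},\dots,a_{s,N})\in A^N$ for $s\in I$. Then some
$\bigl((2d+1)N+\kappa(d)\bigr)$-compressible $c\in\C$ agrees with $c^*$ on
$\bar a_s$ for $\U$-almost all $s$.
\end{lemma}
\begin{proof}
Let $G^0_s$ be the set of $c\in\C$ which agree with $c^*$ on $\bar a_s$. For
$i\in[N]$, let $G^i_s$ be the set of $c\in\C$ with
$c(a_{s,i})\ne c^*(a_{s,i})$. Write $\forall^*$ for ``for $\U$-almost all''. Call
a string $w_1\cdots w_r$ over $\{0,\dots,N\}$ \emph{consistent} if
\[ \forall^*s_1\cdots\forall^*s_r\quad
   G^{w_1}_{s_1}\cap\dots\cap G^{w_r}_{s_r}\ne\emptyset. \]
Iterated quantifiers $\forall^*$ commute with Boolean operations, and deleting
letters preserves consistency.

Let $l\le d+1$ be maximal such that $w\,0^{2d+2-2l}$ is consistent for some
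$w=i_10\,i_20\cdots i_l0$ with $i_1,\dots,i_l\in[N]$. The value $l=0$ is
possible, as witnessed by $c^*$. If $l=d+1$, then all strings obtained by
keeping one letter of each pair are consistent. So for suitable
$s_1,\dots,s_{d+1}$, the $d+1$ points $a_{s_1,i_1},\dots,a_{s_{d+1},i_{d+1}}$
are distinct and shattered, which is impossible. Hence $l\le d$.

Put $r=2d+1-2l\ge1$. Then $w\,0^r$ is consistent, while by maximality
$w\,i\,0^r$ is inconsistent for each $i\in[N]$. Fix $s_1,\dots,s_{2l}$
witnessing all these statements, and let
$G=\C\cap G^{w_1}_{s_1}\cap\dots\cap G^{w_{2l}}_{s_{2l}}$. For
$\bar t\in I^r$ write $G_{\bar t}=G\cap G^0_{t_1}\cap\dots\cap G^0_{t_r}$. Then
\[ \forall^*\bar t\ \ G_{\bar t}\ne\emptyset,\qquad\text{and}\qquad
   J:=\{s\in I\mid\forall^*\bar t\ \ G_{\bar t}\subseteq G^0_s\}\in\U. \]
So for each finite $J_0\subseteq J$ there is $\bar t\in J^r$ with
$\emptyset\ne G_{\bar t}\subseteq\bigcap_{s\in J_0}G^0_s$.

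By compactness, $G\cap\bigcap_{s\in J}G^0_s$ is non-empty. It equals $\C_p$,
where $p$ lists the values prescribed by these sets. Each $G_{\bar t}$ with
$\bar t\in J^r$ is defined by at most $(2l+r)N=(2d+1)N$ of these values, so $p$
is $(2d+1)N$-compressible. Now take a $\kappa(d)$-compressible element of $\C_p$
and apply Lemma~\ref{lem:compose}.
\end{proof}

\subsection{The bound for rounded averages}

The use of the minimax theorem below follows Moran and Yehudayoff \cite{MY} and
Eshel and Kaplan \cite{EK}.

\begin{theorem}\label{thm:average}
For each $\alpha\in[1/2,1)$ and $d\ge1$ there are $k=O_\alpha(d^2)$ and
$n=O_\alpha(2^d)$ such that, whenever $\C\subseteq2^A$ is closed and
$\vc(\C)\le d$, every $c^*\in\C$ is the $\alpha$-rounded average of $n$ elements
which are $k$-compressible in $\C$.
\end{theorem}
\begin{proof}
We may assume $A\neq\emptyset$. Put $\epsilon=(1-\alpha)/3$ and
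\[ N=\lceil C_0(d+1)/\epsilon^2\rceil,\qquad
   n=\lceil C_02^{d+1}/\epsilon^2\rceil,\qquad k=(2d+1)N+\kappa(d). \]
By Theorem~\ref{thm:upper}, $k=O_\alpha(d^2)$. Let $I$ be the set of non-empty
finite sets of $k$-compressible elements of $\C$.

Given $s\in I$, consider the error sets $\{a\mid c(a)\ne c^*(a)\}$ for $c\in s$.
They form a system of VC-dimension at most $d$, whose dual has VC-dimension less
than $2^{d+1}$. Their incidence matrix has finitely many distinct columns, so by
the minimax theorem one of the following holds.
\begin{enumerate}[(1)]
\item There is a probability distribution on $s$ under which the probability of
an error at each $a\in A$ is less than $2\epsilon$.
\item There is a finitely supported probability distribution on $A$ under which
each error set has measure at least $2\epsilon$.
\end{enumerate}
In case (1), Fact~\ref{fact:approx} for the dual system gives
$c_1,\dots,c_n\in s$ such that fewer than $3\epsilon n=(1-\alpha)n$ of them err
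at any one point, and we are done.

So suppose (2) holds for every $s\in I$. By Fact~\ref{fact:approx} there is
$\bar a_s\in A^N$ on which every $c\in s$ differs from $c^*$. Take an
ultrafilter on $I$ containing $\{s\mid c\in s\}$ for each $k$-compressible $c$.
Lemma~\ref{lem:superdense} gives a $k$-compressible $c$ which agrees with $c^*$
on $\bar a_s$ for some $s\ni c$, a contradiction.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:lower}, the bound on $k$ cannot be lowered to
$o(d^2/\log d)$, whatever $n$ is. In \cite[Section~5.4]{BKS}, a rounded average
of $n$ types which are $k$-compressible is turned into an honest definition with
$3nk$ parameter tuples. So Theorem~\ref{thm:average} gives uniform honest
definitions with $O(d^22^d)$ parameter tuples for any formula of VC-dimension at
most $d$.
\end{remark}

\end{document}
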